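\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spn}{span}

\title{Two-sided sparsification of quantum $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of quantum $k$-SAT is a list of projectors, each acting on $k$ out of $n$ qubits. Its solutions are the states annihilated by all of them. They form a subspace, called the ground space. When the projectors are diagonal, this is the solution set of a $k$-CNF.

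We prove that, up to an $\eps$ fraction of the total dimension, the ground space is determined by $\left(C\left(2+\frac1k\log\frac1\eps\right)\right)^k$ of the projectors, and is sandwiched between two subspaces that involve only their qubits. We assume nothing about commutation, geometry or the spectral gap. The bound is optimal up to the absolute constant $C$.

For fixed $k$, this gives a deterministic algorithm that estimates the normalized ground state degeneracy in polynomial time for constant error, and in quasi-polynomial time for inverse-polynomial error. It also shows that states with maximally mixed marginals on $O(\log^k(1/\eps))$ qubits fool the ground space projector. We show that $\Omega(\log^{k-2}(1/\eps))$ is necessary, so Bazzi's theorem does not extend to quantum formulas.
\end{abstract}

\section{Introduction}

Quantum $k$-SAT was introduced by Bravyi \cite{Bravyi} as a quantum version of Boolean satisfiability. Consider $n$ qudits of dimension $d\ge2$. For $S\subseteq[n]$ let $\Hcal_S=(\C^d)^{\otimes S}$, and let $\Hcal=\Hcal_{[n]}$. A subspace of $\Hcal$ is \emph{supported on} $S$ if it has the form $W\otimes\Hcal_{[n]\setminus S}$. A \emph{formula} is a list of subspaces $V_1,\ldots,V_m$, called \emph{terms}, where $V_i$ is supported on a set $S_i$. Let $\Pi_i$ be the orthogonal projector onto $V_i$. The \emph{span} and the \emph{ground space} of the formula are
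$$
V=V_1+\cdots+V_m,\qquad G=V^\perp=\ker(\Pi_1+\cdots+\Pi_m).
$$
The kernel of any sum of local positive semidefinite operators has this form. If $d=2$ and each $V_i$ is spanned by the strings in a subcube, then $V$ is spanned by the solutions of a DNF, and $G$ by the solutions of the complementary CNF. We call this the \emph{diagonal} case.

\paragraph{Complexity measures of formulas.}
The \emph{size} of a formula is $m$. It has \emph{width} $k$ if $|S_i|\le k$ for all $i$. As in the quantum local lemma \cite{AKS}, probability is replaced by \emph{relative dimension}, $\mu(X)=\dim X/d^n$.

\paragraph{Formula approximation.}
One can simplify a formula by deleting terms or by forgetting qudits. For $I\subseteq[m]$ let $V_I=\sum_{i\in I}V_i$. For $J\subseteq[n]$ let $V^J$ be the smallest subspace that contains $V$ and is supported on $J$. In the diagonal case, $V^J$ is obtained by erasing the literals outside $J$ from all terms.

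A narrow DNF is well approximated by a few of its terms. This was shown by Gopalan, Meka and Reingold \cite{GMR}, improved by Lovett and Zhang \cite{LZ}, and made sharp by Lovett, Wu and Zhang \cite{LWZ}. Is the same true for quantum formulas? The classical proofs argue about individual assignments, which are not available when the projectors do not commute. Moreover, the span is unstable: two terms that are arbitrarily close can span a space twice as large as either. We answer the question affirmatively, with approximations from both sides. Throughout, logarithms are in base 2 and
$$
\ell=\ell(k,\eps)=2+\frac1k\log\frac1\eps .
$$

\begin{theorem}[Main result]\label{thm:main}
Let $k\ge1$ and $0<\eps<1$. For every width-$k$ formula there is a set $I\subseteq[m]$ with $|I|\le(9d^3\ell)^k$ such that, for $J=\bigcup_{i\in I}S_i$,
$$
V_I\subseteq V\subseteq V^J\qquad\text{and}\qquad\mu(V^J)-\mu(V_I)\le\eps .
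$$
\end{theorem}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:upper}, and write $s=(9d^3\ell)^k$ for its bound. For qubits, $s=2^{O(k)}$ when $\eps\ge2^{-k}$, and $s=O(\log^k(1/\eps))$ when $k$ is fixed. In Section~\ref{sec:lower} we show that $\max\{2^{k-1},(\ell/4)^k\}$ terms can be necessary for $\eps\le1/2$. So only the constant in the base can be improved.

\subsection{Random restrictions}

Add the terms one at a time, and let
$$
p_i=\mu(V_1+\cdots+V_i)-\mu(V_1+\cdots+V_{i-1})
$$
be the \emph{weight} of the $i$-th term. The weights sum to at most 1. The core of the proof is that their small powers have a bounded sum as well, for every order of the terms.

\begin{lemma}[Weights are concentrated]\label{lem:moment}
For every width-$k$ formula and every $0<\beta\le1$,
$$
\sum_{i=1}^mp_i^\beta\le(d/\beta)^k .
$$
\end{lemma}

In the diagonal case, a bound of this form follows from two lemmas in \cite{LWZ}. They restrict a random $\beta$ fraction of the variables, bound the number of terms that remain useful by an encoding argument, and relate this to the weights by hypercontractivity. We use the same two-step plan. However, we never assign values to the selected qudits. We only record the smallest subspace on them that is needed to contain a given space. The first step then becomes the rank--nullity theorem, and the second becomes an entropy inequality.

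\subsection{Applications}

\subsubsection{Approximate counting of ground states}

Computing the ground state degeneracy of a local Hamiltonian exactly is as hard as $\#\mathsf P$ \cite{BFS}. Additive approximation has been studied as a possible source of quantum advantage. Estimating the fraction of low eigenvalues of a log-local Hamiltonian is hard for the one-clean-qubit class $\mathsf{DQC1}$ \cite{Brandao,GCD}, and so is a related problem on Betti numbers \cite{CC}. Lowe, Kim, Bondesan and Hayakawa \cite{LKBH} prove hardness, for a variant of $\mathsf{DQC1}$, of estimating the dimension of the kernel as a fraction of a low-energy subspace.

For a diagonal formula one can estimate $\mu(G)$ by sampling, or deterministically \cite{Trevisan,GMR}. For a general formula one can run phase estimation on the maximally mixed state, but this needs a quantum computer and a promise on the spectral gap. At constant width, neither is needed.

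\begin{corollary}\label{cor:count}
Suppose that each term is given by $S_i$ and a basis of the corresponding subspace of $\Hcal_{S_i}$, with entries in $\mathbb Q(\sqrt{-1})$. Let $L$ be the input length and let $\eps<1$ be a power of $1/2$. A deterministic algorithm computes $\mu(G)$ to within additive error $\eps$ in time $\poly(L)\cdot d^{O(ks)}$.

If $\mu(G)>\eps$, it also finds a set $J$ of at most $ks$ qudits and a nonzero $\phi\in\Hcal_J$ such that $\phi\otimes\psi\in G$ for all $\psi\in\Hcal_{[n]\setminus J}$.
\end{corollary}

The proof is in Section~\ref{sec:together}. For fixed $k$ and $d$ the running time is $\poly(L)\cdot2^{O(\log^k(1/\eps))}$. In particular, estimating $\mu(G)$ to inverse-polynomial error at constant width is not $\mathsf{DQC1}$-hard, unless $\mathsf{DQC1}$ can be simulated in deterministic quasi-polynomial time. Since $V\neq0$ implies $\mu(V)\ge d^{-k}$, we also obtain a multiplicative approximation scheme for $\dim V$, the quantum version of counting the solutions of a $k$-DNF.

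\subsubsection{Junta theorem}

The quantum version of Friedgut's theorem, due to Rouz\'e, Wirth and Zhang \cite{RWZ}, approximates an operator of small influence by one that acts on few qubits. The number of qubits is exponential in a power of $1/\eps$, and the approximation is in the normalized Hilbert--Schmidt norm. For the projector $\Pi_G$ onto a ground space we obtain a polylogarithmic dependence on $1/\eps$, and operator inequalities.

\begin{corollary}\label{cor:junta}
For every width-$k$ formula there are projectors $P_-\preceq\Pi_G\preceq P_+$, both acting on the same set of at most $ks$ qudits, with $d^{-n}\Tr(P_+-P_-)\le\eps$.
\end{corollary}

\begin{proof}
Let $P_-$ project onto $(V^J)^\perp$ and $P_+$ onto $(V_I)^\perp$.
\end{proof}

When $\mu(G)>\eps$, the state $P_-/\Tr P_-$ is an exact ground state that is maximally mixed outside $J$. Its trace distance from the maximally mixed ground state is at most $\eps/\mu(G)$.

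The corollary has content in the diagonal case too. The approximator of \cite{LWZ} lies below the DNF, and the upper approximator of \cite{GMR} has $(k\log(1/\eps))^{O(k)}$ terms. We obtain an upper approximator on $k(72\ell)^k$ variables, although we do not bound its number of terms by this quantity.

\subsubsection{Bounded independence}

A mixed state is \emph{$t$-uniform} if all its marginals on at most $t$ qudits are maximally mixed. This generalizes $t$-wise independent distributions.

\begin{corollary}\label{cor:fool}
For every width-$k$ formula and every $ks$-uniform state $\rho$, we have $|\Tr(\rho\Pi_G)-\mu(G)|\le\eps$.
\end{corollary}

\begin{proof}
We have $\Tr(\rho P_\pm)=d^{-n}\Tr P_\pm$. Both $\Tr(\rho\Pi_G)$ and $\mu(G)$ lie between these two numbers.
\end{proof}

For diagonal formulas much less independence is enough. Bazzi's theorem \cite{Bazzi}, applied to the sandwiching formulas of \cite{GMR}, gives a bound that is polynomial in $k$ and $\log(1/\eps)$, with an absolute exponent. We show that this fails for quantum formulas.

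\begin{theorem}\label{thm:nobazzi}
Let $k\ge3$ and $0<\eps\le4^{-k}$. There are a width-$k$ formula on qubits and a $t$-uniform state $\rho$, with $t\ge\left\lfloor\frac12(\ell/3)^{k-2}\right\rfloor$, such that $\Tr(\rho\Pi_G)>\mu(G)+\eps$.
\end{theorem}

So for $\eps\le4^{-k}$ and large $k$, the uniformity needed on qubits is $\ell^{\Theta(k)}$. The same lower bound applies to the number of qubits in Corollary~\ref{cor:junta}.

\subsection{Proof overview}

\paragraph{Fresh spaces.}
Project the ground space of the first $i-1$ terms onto $V_i$. The result is a subspace $F_i$ of relative dimension $p_i$. In the diagonal case it is spanned by the inputs whose first satisfied term is the $i$-th one. In general the spaces $F_i$ need not be orthogonal to each other, and we never use that they are.

\paragraph{Restrictions.}
Fix a set $R$ of qudits, and replace every subspace $X$ by $X^R$, the smallest subspace containing it that is supported on $R$. This operation commutes with each projector that acts inside $R$. Applying it to the chain of ground spaces, we find that the numbers $\mu(F_i^R)$, over all terms with $S_i\subseteq R$, sum to at most 1.

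\paragraph{Expansion.}
Now let $R$ contain each qudit with probability $\beta$. A given term lies inside $R$ with probability at least $\beta^k$. When it does, $F_i^R$ is on average much larger than $F_i$: its relative dimension is at least $d^{-k}p_i^\beta$. To see this, we pass to the leading strings of $F_i$ and use the chain rule for entropy. Lemma~\ref{lem:moment} follows.

\paragraph{The upper approximator.}
We add terms greedily, as long as some term increases the span noticeably, and apply Lemma~\ref{lem:moment} twice. Applied to the chosen terms, it shows that the process stops early. At that point no term has a noticeable gain, even after we forget its qudits outside $J$. Applied to these truncated terms, the lemma shows that their total gain is small too.

\paragraph{Related works.}
Hamiltonian sparsification in the sense of Aharonov and Zhou \cite{AZ} and of Basu, Brakensiek and Putterman \cite{BBP} aims to preserve the ground space together with spectral information. Preserving the ground space exactly can require $\binom nk$ terms, as the example in Claim~\ref{clm:terms} shows. We give up an $\eps$ fraction of the dimension, and in return the bound is independent of $n$. We have not found the sparsification question for quantum formulas stated in print, nor an earlier quantitative bound for it.

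Two questions remain open. We do not know whether $\poly(k)$-uniform states fool width-$k$ formulas at constant error. We also do not know whether the running time in Corollary~\ref{cor:count} can be made polynomial in $1/\eps$ for fixed $k$.

\paragraph{Paper organization.}
Section~\ref{sec:upper} proves Lemma~\ref{lem:moment}, Theorem~\ref{thm:main} and Corollary~\ref{cor:count}. Section~\ref{sec:lower} proves the lower bounds.

\section{Upper bounds}\label{sec:upper}

The standard basis of $\Hcal$ is indexed by strings in $[d]^n$. An operator \emph{acts on} $S$ if it is the tensor product of an operator on $\Hcal_S$ with the identity. The \emph{matrix units} on $S$ are the $d^{2|S|}$ operators $\ket b\bra a$ with $a,b\in[d]^S$. They span all operators that act on $S$.

\subsection{Closures and weights}

\begin{definition}[Closure]
For a subspace $X\subseteq\Hcal$ and $R\subseteq[n]$, let
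$$
X^R=\spn\{Ex:\ x\in X,\ E\text{ acts on }[n]\setminus R\}.
$$
\end{definition}

The closure is monotone in $X$ and satisfies $(X+Y)^R=X^R+Y^R$. The first item below shows that this definition agrees with the one in the introduction.

\begin{claim}\label{clm:closure}
Let $X\subseteq\Hcal$ be a subspace and $R,S\subseteq[n]$.
\begin{enumerate}
\item $X$ is supported on $R$ if and only if it is invariant under all operators acting on $[n]\setminus R$. Hence $X^R$ is the smallest subspace that contains $X$ and is supported on $R$.
\item If $P$ acts on $R$, then $P(X^R)=(PX)^R$.
\item If $X$ is supported on $S$, then $X^R=\sum_EEX$, where $E$ ranges over the matrix units on $S\setminus R$. Moreover, $X^R$ is supported on $S\cap R$.
\end{enumerate}
\end{claim}

\begin{proof}
A subspace supported on $R$ is clearly invariant. Conversely, suppose that $X$ is invariant, and write $x\in X$ as $\sum_aw_a\otimes\ket a$, where $a\in[d]^{[n]\setminus R}$. Applying $\ket b\bra a$ shows that $w_a\otimes\ket b\in X$ for all $a,b$. So $X=W\otimes\Hcal_{[n]\setminus R}$, where $W$ is spanned by all vectors $w_a$ arising from elements of $X$.

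The second item holds because $P$ commutes with the operators acting on $[n]\setminus R$.

For the third, each matrix unit on $[n]\setminus R$ is the product of one on $S\setminus R$ and one on $[n]\setminus(R\cup S)$. The latter preserves $X$, which gives the formula. Operators acting on $R\setminus S$ preserve $X$ and commute with each $E$, so they preserve $X^R$. Together with the operators acting on $[n]\setminus R$, they generate all operators acting on $[n]\setminus(S\cap R)$. Now apply the first item.
\end{proof}

\begin{definition}[Fresh space]
Given a formula, let $G_0=\Hcal$ and $G_i=(V_1+\cdots+V_i)^\perp$. The fresh space of the $i$-th term is $F_i=\Pi_iG_{i-1}$.
\end{definition}

\begin{claim}\label{clm:weights}
We have $\mu(F_i)=p_i$. Moreover, $p_i\le\mu(U+V_i)-\mu(U)$ for every subspace $U\subseteq V_1+\cdots+V_{i-1}$.
\end{claim}

\begin{proof}
The kernel of $\Pi_i$ on $G_{i-1}$ is $G_i$, so $\mu(F_i)=\mu(G_{i-1})-\mu(G_i)=p_i$. For the second statement, note that $\mu(U+V_i)-\mu(U)=\mu(V_i)-\mu(V_i\cap U)$. This can only decrease as $U$ grows, and it equals $p_i$ when $U=V_1+\cdots+V_{i-1}$.
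\end{proof}

\subsection{Restrictions}

In the diagonal case, $\mu(F_i^R)$ is the probability that the $i$-th term can still be the first satisfied one after the variables in $R$ are fixed at random. The next lemma bounds these quantities for all formulas.

\begin{lemma}\label{lem:restrict}
For every formula and every $R\subseteq[n]$,
$$
\sum_{i:\,S_i\subseteq R}\mu(F_i^R)\le1 .
$$
\end{lemma}

\begin{proof}
The closures form a chain $\Hcal=G_0^R\supseteq G_1^R\supseteq\cdots\supseteq G_m^R$. If $S_i\subseteq R$, then $\Pi_i$ acts on $R$, and Claim~\ref{clm:closure} gives
$$
\Pi_i(G_{i-1}^R)=F_i^R,\qquad\Pi_i(G_i^R)=(\Pi_iG_i)^R=0 .
$$
So $\Pi_i$ maps $G_{i-1}^R$ onto $F_i^R$, and its kernel contains $G_i^R$. Therefore $\mu(F_i^R)\le\mu(G_{i-1}^R)-\mu(G_i^R)$. The differences $\mu(G_{i-1}^R)-\mu(G_i^R)$ are nonnegative for all $i\in[m]$, and their sum is at most 1.
\end{proof}

\subsection{Expansion}

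We next show that closure enlarges a small subspace substantially. The proof combines two standard tools: leading monomials, and the chain rule argument for Shearer's inequality \cite{CGFS}.

\begin{lemma}\label{lem:deficit}
For every nonzero subspace $F\subseteq\Hcal$ there are numbers $\delta_1,\ldots,\delta_n\in[0,\log d]$ with $\sum_v\delta_v=\log(1/\mu(F))$ such that
$$
\mu(F^R)\ge2^{-\sum_{v\in R}\delta_v}\qquad\text{for all }R\subseteq[n].
$$
\end{lemma}

\begin{proof}
Order $[d]^n$ lexicographically. The \emph{leading string} of a nonzero vector is the largest string on which it has a nonzero coefficient. By Gaussian elimination, the number of distinct leading strings in a subspace equals its dimension. Let $\Lambda$ be the set of leading strings of $F$, and let $\Lambda_R$ be its projection to the coordinates in $R$.

Fix $R$ and put $T=[n]\setminus R$. Let $f\in F$ have leading string $x$, and let $y\in[d]^T$. The vector $\ket y\bra{x_T}f$ lies in $F^R$. It is obtained from $f$ by keeping the strings that agree with $x$ on $T$, and overwriting their $T$-part with $y$. Two strings that agree on $T$ are ordered according to their $R$-parts, so overwriting preserves their order. Hence the leading string of the new vector is $(x_R,y)$. This shows that $\dim F^R\ge|\Lambda_R|\,d^{|T|}$, that is,
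$$
\mu(F^R)\ge|\Lambda_R|\,d^{-|R|}.
$$

Let $\xi$ be uniform on $\Lambda$, and set $\delta_v=\log d-H(\xi_v\mid\xi_1,\ldots,\xi_{v-1})$, where $H$ is Shannon entropy. Then $0\le\delta_v\le\log d$, and $\sum_v\delta_v=n\log d-\log\dim F$ by the chain rule. Since conditioning does not increase entropy,
$$
\log|\Lambda_R|\ge H(\xi_R)\ge\sum_{v\in R}H(\xi_v\mid\xi_1,\ldots,\xi_{v-1})=|R|\log d-\sum_{v\in R}\delta_v .
$$
Combining the last two displays proves the lemma.
\end{proof}

\begin{corollary}\label{cor:expand}
Let $0<\beta\le1$, and let $R$ contain each element of $[n]$ independently with probability $\beta$. For every subspace $F$ and every set $S$ with $|S|\le k$,
$$
\E_R\left[\mathbf 1_{S\subseteq R}\cdot\mu(F^R)\right]\ge(\beta/d)^k\,\mu(F)^\beta .
$$
\end{corollary}

\begin{proof}
We may assume that $F\ne0$. Take $\delta_1,\ldots,\delta_n$ from Lemma~\ref{lem:deficit}. Then
$$
\E\Big[\sum_{v\in R}\delta_v\ \Big|\ S\subseteq R\Big]=\beta\sum_{v\in[n]}\delta_v+(1-\beta)\sum_{v\in S}\delta_v\le\beta\log\frac1{\mu(F)}+k\log d .
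$$
By Jensen's inequality, $\E[\mu(F^R)\mid S\subseteq R]\ge d^{-k}\mu(F)^\beta$. Finally, $\Pr[S\subseteq R]\ge\beta^k$.
\end{proof}

\subsection{Putting everything together}\label{sec:together}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Choose $R$ as in Corollary~\ref{cor:expand} and take expectations in Lemma~\ref{lem:restrict}. Using $\mu(F_i)=p_i$, we get
$$
1\ge\sum_{i=1}^m\E_R\left[\mathbf 1_{S_i\subseteq R}\cdot\mu(F_i^R)\right]\ge(\beta/d)^k\sum_{i=1}^mp_i^\beta . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$
\beta=\frac1\ell\le\frac12,\qquad M=(d\ell)^k,\qquad\eta=\Big(\frac\eps M\Big)^2,\qquad\gamma=\frac\eta{d^{2k}} .
$$
By Lemma~\ref{lem:moment}, the weights of every width-$k$ formula satisfy $\sum_ip_i^\beta\le M$. We construct $I$ by the following procedure, which stops because each step increases $\dim V_I$.
\begin{center}
\begin{minipage}{0.8\textwidth}
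\textbf{Start with} $I=\emptyset$.\\
\textbf{While} some $i\in[m]$ has $\mu(V_I+V_i)-\mu(V_I)\ge\gamma$, \textbf{add} one such $i$ to $I$.\\
\textbf{Return} $I$ and $J=\bigcup_{i\in I}S_i$.
\end{minipage}
\end{center}

We first bound the size. The chosen terms, in the order in which they were chosen, form a width-$k$ formula whose weights are all at least $\gamma$. Therefore
$$
|I|\le M\gamma^{-\beta}=(d\ell)^k\cdot d^{4k\beta}\cdot\ell^{2k/\ell}\cdot\eps^{-2/\ell}.
$$
Here $d^{4k\beta}\le d^{2k}$ and $\ell^{2/\ell}\le e^{2/e}<9/4$. Also $\eps^{-2/\ell}\le4^k$, because $\log(1/\eps)\le k\ell$. This gives $|I|\le(9d^3\ell)^k$.

We now bound the error. Let $U=V_I$, which is supported on $J$. Fix $i\in[m]$ and a matrix unit $E$ on $S_i\setminus J$. Since $EU\subseteq U$, the operator $E$ induces a linear map from $(U+V_i)/U$ onto $(U+EV_i)/U$. As the procedure has stopped,
$$
\mu(U+EV_i)-\mu(U)\le\mu(U+V_i)-\mu(U)<\gamma .
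$$
By Claim~\ref{clm:closure}, $V_i^J$ is a sum of at most $d^{2k}$ subspaces $EV_i$. Hence
\begin{equation}\label{eq:gain}
\mu(U+V_i^J)-\mu(U)<d^{2k}\gamma=\eta .
\end{equation}

Consider the formula that lists the terms $V_i$ for $i\in I$, followed by $V_1^J,\ldots,V_m^J$. It has width $k$ by Claim~\ref{clm:closure}, and its span is $V^J$. Let $q_1,\ldots,q_m$ be the weights of its last $m$ terms. They sum to $\mu(V^J)-\mu(U)$, and each is less than $\eta$ by \eqref{eq:gain} and Claim~\ref{clm:weights}. Applying Lemma~\ref{lem:moment} to this formula,
$$
\mu(V^J)-\mu(V_I)=\sum_{i=1}^mq_i\le\eta^{1-\beta}\sum_{i=1}^mq_i^\beta\le\eta^{1/2}M=\eps .
$$
The inclusions $V_I\subseteq V\subseteq V^J$ hold by definition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Run the procedure above. The threshold $\gamma$ is rational, since $\eps$ is a power of $1/2$. There are at most $s+1$ rounds, and each examines at most $m$ subspaces $V_I+V_i$. Such a subspace is supported on at most $k(s+1)$ qudits. On these qudits it is spanned by at most $(s+1)d^{k(s+1)}$ vectors, whose nonzero entries are entries of the input. So its dimension can be computed exactly by Gaussian elimination in time $\poly(L)\cdot d^{O(ks)}$. We output $1-\mu(V_I)$, which lies between $\mu(G)$ and $\mu(G)+\eps$.

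If $\mu(G)>\eps$, then $\mu(V^J)\le\mu(V)+\eps<1$. Write $V^J=W\otimes\Hcal_{[n]\setminus J}$. Claim~\ref{clm:closure} gives an explicit spanning set for $W$, from which we compute a nonzero $\phi\in W^\perp$ within the same time bound. Then $\phi\otimes\psi\in(V^J)^\perp\subseteq G$ for all $\psi$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $d=2$. We begin with the number of terms, for which diagonal examples suffice. The second example below is the threshold function, which serves the same purpose in \cite{LWZ}.

\begin{claim}\label{clm:terms}
Let $0<\eps\le1/2$. There is a width-$k$ formula such that every $I$ with $\mu(V)-\mu(V_I)\le\eps$ has $|I|\ge\max\{2^{k-1},(\ell/4)^k\}$.
\end{claim}

\begin{proof}
We give one example for each quantity. First, on $k$ qubits, take one term for each of the $2^k$ basis vectors. Then $|I|\ge(1-\eps)2^k\ge2^{k-1}$.

For the second quantity we may assume that $\ell\ge4$. Let $N=\lceil\log(1/\eps)\rceil-1\ge k$. On $N$ qubits, take one term for each $k$-subset $A\subseteq[N]$, spanned by the strings that are 1 on $A$. The indicator string of $A$ satisfies only this term. Omitting the term therefore loses relative dimension at least $2^{-N}>\eps$. So $|I|=\binom Nk\ge(N/k)^k\ge(\ell-3)^k\ge(\ell/4)^k$.
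\end{proof}

The next example is not diagonal. It is a history state construction in the style of Feynman and Kitaev \cite{KSV}. Its clock walks through the strings of a fixed Hamming weight, a known way to save clock qubits (see for example \cite{CHLS}).

\begin{lemma}\label{lem:history}
Let $1\le r<N$ and $h=\big\lfloor\frac12\binom Nr\big\rfloor$. There are a formula of width $r+2$ on qubits and an $h$-uniform state $\rho$ such that
$$
\Tr(\rho\Pi_G)-\mu(G)\ge\tfrac23\cdot2^{-N}.
$$
\end{lemma}

\begin{proof}
Let $m=\binom Nr-1$. List the $r$-subsets of $[N]$ as $A_0,\ldots,A_m$ so that $|A_{j-1}\cup A_j|=r+1$ for all $j\in[m]$. The revolving-door order \cite[Section 7.2.1.3]{Knuth} has this property. We use $N$ clock qubits and $m$ data qubits, so $n=N+m$. Let $Z_j$ be the Pauli $Z$ operator on the $j$-th data qubit.

The term $V_j$ is supported on the clock qubits in $A_{j-1}\cup A_j$ and on the $j$-th data qubit. On these $r+2$ qubits it is spanned by the two vectors
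$$
\ket{1_{A_{j-1}}}\ket b-(-1)^b\ket{1_{A_j}}\ket b,\qquad b\in\{0,1\},
$$
where $1_A$ is the indicator string of $A$ inside $A_{j-1}\cup A_j$.

Both clock patterns have weight $r$, so every $\Pi_j$ preserves the Hamming weight of the clock. Hence $G$ is the direct sum of its intersections with the sectors of fixed clock weight. We describe its intersection $G'$ with the sector of weight $r$. Write $\ket j$ for the indicator string of $A_j$ on all $N$ clock qubits. In this sector, $V_j$ consists of the vectors $\ket{j-1}\otimes\psi-\ket j\otimes Z_j\psi$, where $\psi$ is any vector on the data qubits. Therefore
$$
G'=\Big\{\sum_{j=0}^m\ket j\otimes Z_1\cdots Z_j\psi\ :\ \psi\in(\C^2)^{\otimes m}\Big\},\qquad\dim G'=2^m .
$$

Define
$$
B=\sum_{j=0}^{h-1}\big(\ket j\bra{j+h}+\ket{j+h}\bra j\big)\otimes Z_{j+1}\cdots Z_{j+h},\qquad\rho=\frac{\mathrm{Id}+B}{2^n}.
$$
The operator $B$ is Hermitian and traceless. Its square is the projector onto the clock states $\ket0,\ldots,\ket{2h-1}$. So $\|B\|\le1$, and $\rho$ is a state.

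Consider the partial trace of one summand of $B$ onto a set of at most $h$ qubits. If the set misses one of the $h$ data qubits on which the summand applies $Z$, the partial trace is zero. Otherwise the set contains no clock qubit, and the partial trace is again zero, because $\ket j\bra{j+h}$ is traceless. Thus $\rho$ is $h$-uniform.

The operator $B$ preserves the sector of weight $r$ and vanishes on the other sectors. By the description of $G'$, every unit vector $g\in G'$ has $\bra gB\ket g=2h/(m+1)\ge2/3$. We conclude that
$$
\Tr(\rho\Pi_G)-\mu(G)=2^{-n}\Tr(B\Pi_G)\ge2^{-n}\cdot2^m\cdot\tfrac23=\tfrac23\cdot2^{-N}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nobazzi}]
Apply Lemma~\ref{lem:history} with $r=k-2$ and $N=\lfloor\log(1/\eps)\rfloor-1$. Note that $N\ge2k-1>r$. Since $2^{-N}\ge2\eps$, the error is at least $4\eps/3$. We have $\ell\ge4$ and $k\ge3$, so $N/k\ge\ell-2-2/k\ge\ell/3$. Hence
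$$
\binom Nr\ge(N/k)^{k-2}\ge(\ell/3)^{k-2}. \qedhere
$$
\end{proof}

\end{document}
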